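\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\head}[1]{\par\vspace{2ex}\noindent{\bf #1}}
\newcommand{\itm}[1]{\par\vspace{1ex}\noindent{\rm (#1)}}

\begin{document}

\title{{\bf ON THE CUBIC SYSTEMS WITH TWO CENTERS AND DULAC'S THEOREM IN HIGHER DEGREE}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that a planar cubic system with two nondegenerate centers either has a rational integrating factor or is algebraically reversible with respect to the line through the centers. The same alternative holds for a single center whose period annulus ends at a saddle loop. This establishes \.Zo\l\c{a}dek's conjecture for these systems, with no assumption of symmetry or of closeness to a known system. Three centers not on a line, or any four centers, force a first integral of Darboux type.

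These results come from an extension of Dulac's theorem on quadratic centers to every degree. A foliation of degree $d$ with more than $(d-2)^2$ Morse centers is either of Darboux type or a limit of rational pull-backs in which some of the centers come from regular points. No focal values are computed. We move the centers across the leaves and show that the resulting deformations fill algebraic families.
\end{abstract}

\section{Introduction.}

We consider polynomial systems
\begin{equation}\label{sys}
\dot x=P(x,y),\qquad \dot y=Q(x,y)
\end{equation}
together with the foliation $\cF$ of the complex projective plane $\PP^2$ defined by $Q\,dx-P\,dy=0$. The degree $d$ of $\cF$ is the number of its tangencies with a general line. It does not exceed the degree of (\ref{sys}). A singular point is a {\it Morse center} if near it the defining form is a nonvanishing multiple of $dF$, where $F$ is holomorphic with a nondegenerate critical point. The real Morse centers of a real system are its nondegenerate centers and its integrable saddles, that is the hyperbolic saddles at which the trace and all saddle quantities vanish.

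Our goal is to find the global reason for the existence of such points. Two reasons are classical.

The system is {\it of Darboux type} if it has a rational integrating factor. Equivalently, it has a first integral $e^{f_0}\prod f_i^{\lambda_i}$ with $f_0$ rational and the other $f_i$ polynomial.

A Morse center $p$ is {\it rationally reducible} if $\cF=\varphi^*\cF_1$, where $\varphi$ is a dominant rational map to a smooth projective surface, $\varphi$ is holomorphic at $p$, and $\varphi(p)$ is a regular point of the foliation $\cF_1$. The typical such map is a fold, which gives a symmetry. We call a real center $p$ {\it algebraically reversible with respect to a line} through $p$ if there is a real analytic involution near $p$, given by algebraic functions, which has this line as its fixed set and maps each orbit to itself.

Dulac \cite{Du} proved that all quadratic centers are of Darboux type, and Cerveau and Lins Neto \cite{CL} extended this to foliations of degree two. \.Zo\l\c{a}dek \cite{Zo} conjectured that every nondegenerate polynomial center is integrable in quadratures or algebraically reversible; see \cite{CS}, \cite{GL}, \cite{Ga} for discussions. For cubic systems this has been verified in many special families by computing focal values, and the experiments in \cite{Bo} indicate how large a complete list would be. Cubic systems with two centers have been classified under a $\mathbb{Z}_2$-symmetry \cite{LL}. Iliev, Li and Yu \cite{ILY} treated the cubic perturbations of $H=\frac12y^2-\frac12x^2+\frac14x^4$ which are linear in the small parameter. After four Melnikov functions they found that the centers persist only in Hamiltonian systems, in systems reversible in $y$, and in one more family of Darboux type. In arbitrary degree, the Hamiltonian, the logarithmic and certain pull-back families are known to be components of the center variety \cite{Il}, \cite{Mo}, \cite{Za}, \cite{LN}. These results describe a neighborhood of a system whose integrability is already understood.

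We assume only the existence of the centers. Our results are as follows.

\head{Theorem 1.} {\it Let a real cubic system have a nondegenerate center $p$ and a second real Morse center $q$. Then either the system is of Darboux type, or $p$ is algebraically reversible with respect to the line $pq$. In the latter case the system is the pull-back of a foliation on a surface by a dominant rational map invariant under the involution.}

\head{Corollary 1.} {\it The same alternative holds for every nondegenerate center of a real cubic system whose period annulus is bounded by a homoclinic loop of a hyperbolic saddle $q$.}

\vspace{2ex}
In particular, it holds for every cubic system close to the 8-loop Hamiltonian system which keeps one of its centers. With more centers, only the first possibility remains.

\head{Theorem 2.} {\it A real or complex cubic system with three Morse centers not on a line, or with four Morse centers, is of Darboux type.}

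\vspace{2ex}
An example in Section 7 shows that three centers on a line do not suffice. Both theorems are refinements of the case $d=3$ of the following general result.

\head{Theorem 3.} {\it Let $\cF$ be a foliation of degree $d\geq2$ on $\PP^2$ with $c>(d-2)^2$ Morse centers. Then one of the following holds:}

\itm{i} {\it $\cF$ is of Darboux type.}

\itm{ii} {\it $d\geq3$, and $\cF$ is a limit of foliations of degree $d$ in which the $c$ centers persist and at least $c-(d-2)^2$ of them are rationally reducible.}

\vspace{2ex}
For $d=2$ this is Dulac's integrability theorem, obtained here without computation. For $d=3,4,5$ it applies from $2$, $5$, $10$ centers on, out of $13$, $21$, $31$ singular points. We do not settle the whole cubic center problem: the systems with exactly one Morse center are not covered. We do not claim that the bound $(d-2)^2$ is optimal.

The proof has three steps. First we deform $\cF$ so that the centers move to neighboring leaves while the transverse dynamics is unchanged. Such deformations are the unfoldings of Suwa and G\'omez-Mont \cite{Su}, \cite{GM}, and we construct them by Kuranishi's method. Next we show that the unfoldings which fix the restriction of $\cF$ to a line are cut out by algebraic equations. These equations come from the involutions at the tangency points, invariants familiar from the study of dicritical singularities \cite{CG}. Finally, we deform the images of lines along the leaves of the resulting foliation in higher dimension. The idea of deforming rational curves along leaves is due to Loray, Pereira and Touzet \cite{LPT2}. It led to the structure theorem for foliations of degree three on $\PP^3$, see also \cite{CLP}. There the foliation in higher dimension is given, whereas here it has to be produced from the centers.

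\section{Unfoldings and their restriction to a line.}

Fix $d\geq2$. A foliation of degree $d$ is given by a form $\omega\in V=H^0(\PP^2,\Omega^1(d+2))$ with isolated zeros. Contraction with $\omega$ gives the exact sequence
\begin{equation}\label{kos}
0\to T\cF=\cO(1-d)\to T\PP^2\to\cI(d+2)\to0,
\end{equation}
where $\cI$ is the ideal of the singular scheme, whose length is $d^2+d+1$. We write $X$ for a local generator of $T\cF$. Local calculations are made in affine charts, where sections of $\cO(k)$ are polynomials of degree at most $k$. A {\it very general} point of a variety is one outside a countable union of proper subvarieties.

A form is of Darboux type when
$$AB\,d\omega+(B\,dA-A\,dB)\wedge\omega=0$$
for some nonzero polynomials $A,B$. This equation is homogeneous in $A$ and in $B$. Hence {\it the forms of Darboux type make up a countable union of Zariski closed sets.} They include the forms with a rational first integral.

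We call $\eta\in V$ an {\it unfolding} of $\omega$ with {\it potential} $g\in H^0(\cO(d+2))$ if
\begin{equation}\label{unf}
\omega\wedge\eta=\omega\wedge dg+g\,d\omega .
\end{equation}
For a curve $\omega_t$ with velocity $\eta$, this is the integrability condition of $\omega_t+g\,dt$. The potential determines $\eta$ up to a multiple of $\omega$. The vectors tangent to the $GL_3$-orbit of $\omega$ are unfoldings. Their potentials are $\omega(\zeta)$ with $\zeta\in H^0(T\PP^2)$, and by (\ref{kos}) they form a space of dimension 8.

For $\eta=0$ and $g\neq0$, equation (\ref{unf}) says that $\omega/g$ is closed. Let $W\subset V$ be the Zariski open set of forms with isolated zeros which have no such $g$. It contains all foliations not of Darboux type. For $\omega\in W$, the potential $g_\eta$ of an unfolding is unique.

Let $F_t$ be first integrals of $\omega_t$ near a regular point, with $dF_t=\lambda_t\omega_t$ and $\lambda_t\neq0$. Differentiating in $t$, we see that $\partial_tF/\lambda$ solves (\ref{unf}) locally. Any other local solution differs from it by $k(F)/\lambda$ for some function $k$. So, given a potential $g$, we can replace $F_t$ by $F_t+t\,k(F_t)$ and obtain
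\begin{equation}\label{pot}
\partial_tF=\lambda g\quad\mbox{at } t=0 .
\end{equation}

A line $L$ is {\it admissible} for $\omega$ if it contains no singular point and $\omega|_L$ has $d$ simple zeros. The map sending a regular point to the tangent line of its leaf is generically \'etale. Thus a general line is admissible, and its tangency points avoid any given curve. At a tangency point, $F|_L$ has a nondegenerate critical point. It therefore defines a germ of involution of $L$, which exchanges the two points on the same local leaf. The $d$ tangency points together with their involutions are called the {\it data} of $\omega$ on $L$.

\head{Lemma 1.} {\it Let $L$ be admissible for all the forms below.}

\itm{i} {\it If $\eta$ is an unfolding whose potential vanishes on $L$, then the data on $L$ are stationary in the direction $\eta$.}

\itm{ii} {\it Let $\omega_t$ and $\omega'_t$ be holomorphic curves in $V$ with the same data on $L$ for every $t$. If the velocity of $\omega_t$ at $t=0$ is an unfolding, then so is that of $\omega_t'$. If $\omega_t$ is constant, the latter has a potential vanishing on $L$.}

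\itm{iii} {\it If a nonzero rational one-form on $L$ is invariant under the $d$ involutions, then $\omega$ is of Darboux type.}

\head{Proof.} (i) By (\ref{pot}), we have $F_t|_L=F_0|_L+O(t^2)$.

(ii) Near a point of $L$, choose $F_t$ satisfying (\ref{pot}). Then $F_t|_L$ extends to a submersive local first integral $F'_t$ of $\omega'_t$, holomorphic in $t$. This is clear at a point of transversality. At a tangency point it holds because the functions invariant under the involution are exactly the restrictions of the first integrals.

Write $dF'_t=\lambda'_t\omega'_t$ and put $g'=\partial_tF'/\lambda'$ at $t=0$. This is a local solution of (\ref{unf}) for the second curve. Since $\lambda\omega|_L=\lambda'\omega'|_L$, its restriction to $L$ is
$$g'|_L=g\cdot\frac{\omega'|_L}{\omega|_L},$$
which does not depend on the choices. Two local solutions which agree on $L$ coincide. So the $g'$ glue to a section of $\cO(d+2)$ near $L$. The complement of a neighborhood of $L$ is compact in $\CC^2$, and by Hartogs' theorem $g'$ extends to $\PP^2$. For constant $\omega_t$, take $g=0$.

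(iii) Near every point of $L$, the given form is the restriction of a unique form $k(F)\,dF$ with $k$ meromorphic. These glue to a closed meromorphic form defining $\cF$ near $L$. By Levi's extension theorem it extends to $\PP^2$, and so it is rational. $\Box$

\section{Construction of the unfoldings.}

We now move the centers across the leaves. The only obstruction lies in $H^2(\PP^2,T\cF)$, whose dimension is
$$h=\tfrac12(d-2)(d-3).$$

\head{Proposition 1.} {\it Let $p_1,\ldots,p_c$ be some of the Morse centers of $\omega$. There are a ball $T$ of dimension at least $c-h$ and a holomorphic family $\omega_t\in V$, $t\in T$, with $\omega_0=\omega$, such that the continued singular points $p_i(t)$ are Morse centers. Every tangent vector $\xi$ to $T$ gives an unfolding with a potential $g_\xi$ linear in $\xi$, and:}

\itm{i} {\it For general $t$, the map $\xi\mapsto(g_\xi(p_1),\ldots,g_\xi(p_c))$ is injective. If $d\leq3$, it is bijective at $t=0$.}

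\itm{ii} {\it At all other singular points, $g_\xi$ belongs to $\cI$.}

\head{Proof.} Choose disjoint balls $B_i$ around the $p_i$, containing no other singular points, on which $\omega=k_i\,dF_i$ with $F_i(p_i)=0$. Let $\chi_i$ be a smooth function with compact support in $B_i$, equal to 1 near $p_i$. For small $u\in\CC^c$ put
$$\omega^u=k_i\,d(F_i+u_i\chi_i)\ \mbox{ on } B_i,\qquad \omega^u=\omega\ \mbox{ elsewhere}.$$
This smooth form differs from $\omega$ only on the compact set $K=\bigcup{\rm supp}\,d\chi_i$, which contains no singular point. We look for a complex structure in which $\omega^u$ has type $(1,0)$.

Through the isomorphism $T\PP^2\cong\Omega^1(3)$, the $(1,0)$-part of $\omega^u$ defines a smooth bundle map $X^u:\cO(1-d)\to T^{1,0}$. Outside $K$ it is the map in (\ref{kos}). Near $K$ it is an isomorphism onto the kernel of $\omega^u$ in $T^{1,0}$. Choose a smooth section $\zeta$ of $T^{1,0}(-d-2)$ with $\omega(\zeta)=1$ near $K$. For a small $(0,1)$-form $\nu$ with values in $\cO(1-d)$, define
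$$\mu=X^u\nu-\frac{(\omega^u)^{0,1}}{\omega^u(\zeta)}\,\zeta,\qquad
D_j=\partial_{\bar z_j}+\mu(\partial_{\bar z_j}),\quad j=1,2,$$
where the second term of $\mu$ is zero outside $K$. The fields $D_1,D_2$ span the $(0,1)$-space of an almost complex structure, and $\omega^u(D_j)=0$.

The bracket $[D_1,D_2]$ lies in $T^{1,0}$. Near $K$ it is annihilated by $\omega^u$, because there $\omega^u$ is proportional to a closed form. Outside $K$ we have $D_j=\partial_{\bar z_j}+a_jX$, and so
$$[D_1,D_2]=(D_1a_2-D_2a_1)X .$$
It follows that everywhere, including the singular points,
$$[D_1,D_2]\,d\bar z_1\wedge d\bar z_2=X^u\,\Phi(u,\nu),$$
where $\Phi(u,\nu)$ is a $(0,2)$-form with values in $\cO(1-d)$. The map $\Phi$ is holomorphic from a neighborhood of zero in $\CC^c\times C^{k+1,\alpha}$ to the H\"older space $C^{k,\alpha}$. It vanishes at zero, and its derivative in $\nu$ there is $\bar\partial$.

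Put $\nu=\bar\partial^*\beta$ with $\beta$ orthogonal to the harmonic $(0,2)$-forms. These harmonic forms make up a space of dimension $h$, and $\bar\partial\bar\partial^*$ is invertible on its orthogonal complement. By the implicit function theorem there is a holomorphic $\beta(u)$, with $\beta(0)=0$, for which $\Phi$ is harmonic. It is smooth by elliptic regularity. The equation $\Phi=0$ is now a system of $h$ analytic equations in $u$. Let $T$ be a small ball in a resolution of an irreducible component of its zero set, centered at a point over $u=0$. Then $\dim T\geq c-h$, and $u:T\to\CC^c$ is an immersion at a general point. If $d\leq 3$, there are no equations and $T$ is a ball in $\CC^c$.

Since $\mu$ is holomorphic in $t$, the fields $D_1,D_2,\partial_{\bar t_j}$ define an integrable complex structure on $T\times\PP^2$. We obtain a holomorphic family of surfaces with central fiber $\PP^2$. As $H^1(T\PP^2)=0$, this family is holomorphically trivial after shrinking $T$.

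The functions $F_i+u_i\chi_i$, and the local first integrals of $\omega$ outside the supports of the $\chi_i$, are holomorphic in the new structure. They define a foliation outside the sets $T\times\{q\}$, where $q$ runs over the remaining singular points. These sets are complex submanifolds of codimension two, so the foliation extends across them. In a holomorphic trivialization it is given by an integrable form
$$\Omega=\omega_t+\sum g_j\,dt_j$$
with values in some $\cO(k)$. The form $\omega_0$ defines $\cF$ and has isolated zeros. Hence $k=d+2$, and we may take $\omega_0=\omega$.

Near $p_i$, the form $\Omega$ is a nonvanishing multiple of $d(F_i+u_i)$. So $p_i(t)$ is a Morse center, and $g_\xi(p_i)$ is a nonzero multiple of $du_i(\xi)$. This proves (i).

Near another singular point $q$, the lift of $\xi$ given by the original smooth product structure is annihilated by $\Omega$. Therefore $g_\xi=\omega_t(w)$ for a smooth vertical vector field $w$. The holomorphic part of the Taylor series of this identity shows that $g_\xi\in\cI$ modulo every power of the maximal ideal. Since $\cI$ has finite colength, this proves (ii). $\Box$

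\section{Algebraic families of unfoldings.}

Let $\cC$ be the set of tuples $a=(\omega_a,p_1,\ldots,p_c)$, where $\omega_a\in W$ and the $p_i$ are distinct Morse centers of $\omega_a$. The tuples in which the $p_i$ are merely nondegenerate singular points form a variety \'etale over $W$. By the Poincar\'e--Lyapunov theorem, $\cC$ is Zariski closed in it (see \cite{LN}). We identify tangent vectors to $\cC$ with elements of $V$. For an unfolding $\eta$ we put
$${\rm ev}(\eta)=(g_\eta(p_1),\ldots,g_\eta(p_c)).$$

From now on, $a_*\in\cC$ is a point {\it not of Darboux type}, and $\cC_1$ is an irreducible component of $\cC$ through $a_*$. A very general point of $\cC_1$ is then not of Darboux type either. Fix a line $L$ admissible for $a_*$.

The Taylor coefficients of the involutions on $L$ are algebraic functions of $\omega$. They become regular when the tangency points are ordered. So having the same data on $L$ is a Zariski closed equivalence relation on the set of forms for which $L$ is admissible. The generic rank on $\cC_1$ of the map given by the tangency points and the first $k$ coefficients stabilizes as $k$ grows.

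Therefore there is a dense Zariski open set $\cC^\circ\subset\cC_1$, consisting of smooth points of $\cC$, on which the equivalence classes are locally the fibers of a submersion. Their tangent vectors are those along which the data are stationary. Denote by $Z_L(a)$ the component through $a$ of the class of $a$ in $\cC^\circ$. It is an algebraic variety. By Lemma 1 (i) and (ii),
\begin{equation}\label{tan}
T_aZ_L(a)=\{\eta\in T_a\cC_1:\ \eta\mbox{ is an unfolding and } g_\eta|_L=0\}.
\end{equation}
We shrink $\cC^\circ$ so that ev has constant rank on these spaces.

\head{Proposition 2.} {\it The following statements hold:}

\itm{i} {\it The rank of {\rm ev} on $T_aZ_L(a)$ is at least $c-\frac12(d-1)(d-2)$.}

\itm{ii} {\it Every $a_0\in\cC^\circ$ lies on an irreducible $GL_3$-invariant subvariety $Z\subset\cC_1$ such that, for general $a\in Z$, all vectors of $T_aZ$ are unfoldings and $Z_L(a)\subset Z$.}

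\itm{iii} {\it The form $\Omega(\eta,\zeta)=g_\eta+\omega_a(\zeta)$ defines an algebraic foliation $\cG$ of codimension one on $Z\times\PP^2$. For $z\in L$, the varieties $Z_L(a)\times\{z\}$ are tangent to $\cG$.}

\head{Proof.} (i) Apply Proposition 1 at a point of $\cC^\circ$. Near this point, the family and its $GL_3$-translates lie in $\cC^\circ$. At a general $t$, the potentials of this enlarged family form a space of dimension $\dim T+8$. The kernel of ev in it consists of the potentials $\omega(\zeta)$.

Vanishing on $L$ imposes at most $d+3$ conditions. If $\omega(\zeta)$ vanishes on $L$, then $\zeta|_L$ is a section of $T\cF|_L=\cO(1-d)$ and so is zero. Such $\zeta$ form a space of dimension $h^0(T\PP^2(-1))=3$. The rank in question is therefore at least
$$(c-h+8)-(d+3)-3=c-\tfrac12(d-1)(d-2).$$

(ii) Consider the irreducible closed subvarieties of $\cC_1$ through $a_0$ whose tangent vectors at a general point are unfoldings. The point $a_0$ is one of them. Let $Z$ be one of maximal dimension. The closure of $GL_3\cdot Z$ has the same property, so $Z$ is invariant.

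The pairs $(a,b)\in(Z\cap\cC^\circ)\times\cC^\circ$ with the same data on $L$ form an algebraic set. Let $\Gamma$ be its irreducible component containing the diagonal. It contains $\{a\}\times Z_L(a)$ for general $a$. The closure $Z'$ of its second projection contains $Z$. At a general point of $Z'$, every tangent vector is the projection of the velocity of an arc in $\Gamma$, and the first projection of this velocity is an unfolding. By Lemma 1 (ii), so is the second. By maximality, $Z'=Z$.

(iii) Away from the singular points, $\ker\Omega$ is spanned by $X$ and by lifts $v_j$ of local coordinate vector fields on $Z$. Equation (\ref{unf}) says that $[v_j,X]$ is a multiple of $X$. So the vertical field $[v_j,v_k]$ preserves the foliation of each fiber, and $\omega_a([v_j,v_k])$ solves (\ref{unf}) with $\eta=0$. This expression does not depend on the lifts. It is thus a section of $\cO(d+2)$ outside a finite set, and hence on $\PP^2$. It vanishes because $\omega_a\in W$. Therefore $\Omega$ is integrable. The last claim follows from (\ref{tan}). $\Box$

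\section{Deformation of lines along the leaves.}

Take $a_0\in\cC^\circ$ not of Darboux type, and let $Z$ and $\cG$ be as in Proposition 2. Since $Z$ is $GL_3$-invariant, the conclusions of that proposition hold for a general pair consisting of a point $a\in Z$ and a line $L$. In this section and the next, the pair $(a,L)$ is very general. In particular, the foliation $\cF_a$ is not of Darboux type.

We use the following known result \cite[Section 2]{LPT1}: {\it for a foliation $\cG$ on a projective manifold, there are a dominant rational map $\psi$ to a projective manifold $M$ and a foliation $\cG_0$ on $M$ such that $\cG=\psi^*\cG_0$, and no algebraic subvariety of positive dimension through a very general point of $M$ is tangent to $\cG_0$.}

Apply it to a projective model of $Z\times\PP^2$. Write $\dim M=r+1$, and let $\Omega_0$ be a form defining $\cG_0$, with values in a line bundle $N_0$.

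Only finitely many prime divisors of $Z_{\rm reg}\times\PP^2$ are mapped by $\psi$ into subsets of codimension at least two. Each of them induces a divisorial valuation of $\CC(M)$. After blowing up $M$ we may assume that these valuations are divisors on $M$, by Zariski's lemma \cite[Lemma 2.45]{KM}. Then, outside a set of codimension two, $\psi$ is holomorphic and takes values in the regular locus of $\cG_0$. Hence
$$\varphi=\psi(a,\cdot)$$
has these two properties on the complement $S$ of a finite subset of $\PP^2$. We remove the singular points of $\cF_a$ from $S$ as well. The line $L$ lies in $S$.

On $S$ we have the vector bundle $E=\varphi^*T\cG_0$ of rank $r$ and the map
$$s=d\varphi:\ T\cF_a\to E .$$
The map $\varphi$ is not constant, because $\varphi^*\cG_0=\cF_a$. If $s$ were zero, $\varphi$ would give a rational first integral of $\cF_a$. So $s\neq0$, $r\geq1$, and the image of $\varphi$ is a surface.

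\head{Proposition 3.} {\it One has $\deg E|_L\leq-r$.}

\head{Proof.} Assume that $\deg E|_L>-r$, and put $f_0=\varphi|_L:\PP^1\to M$. These curves cover a dense subset of $M$ as $(a,L)$ varies, so $f_0^*TM$ is a sum of line bundles of nonnegative degree. Hence the variety $H$ of maps from $\PP^1$ to the regular locus of $\cG_0$ is smooth near $f_0$, with $T_fH=H^0(f^*TM)$. We replace $H$ by a small irreducible Zariski neighborhood of $f_0$. By Riemann--Roch,
$$K_f=H^0(f^*T\cG_0)\neq0\quad\mbox{for all } f\in H .$$

The $d$ tangency points of $\cF_a$ with $L$ avoid the zero divisor of $\varphi^*\Omega_0$. So they are simple tangencies of $f_0$ with $\cG_0$, with the same involutions. They persist for $f$ near $f_0$. Their positions and the Taylor coefficients of their involutions are regular functions on an \'etale neighborhood of $f_0$ in $H$. As in Section 4, through a general $f$ there passes a smooth algebraic variety $H_f$ on which all these functions are constant, and $T_fH_f$ is the common kernel of their differentials.

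If $v\in K_f$, then the composition of $f$ with any local first integral of $\cG_0$ is stationary in the direction $v$. Therefore $K_f\subset T_fH_f$.

Suppose that equality holds for general $f$. Then for every $z\in\PP^1$ the variety $\{f'(z):f'\in H_f\}$ is tangent to $\cG_0$. For general $z$ it has positive dimension, because $K_f\neq0$. Such varieties pass through the general point of $M$, contrary to the choice of $\cG_0$.

So for general $f$ there is a vector $v\in T_fH_f$ with
$$n_f=\Omega_0(v)\in H^0(f^*N_0),\qquad n_f\neq0 .$$
Let $F$ be a submersive local first integral of $\cG_0$ near the image of one of the $d$ tangency points. For all $f'\in H_f$ near $f$, the function $F\circ f'$ is invariant under one and the same involution. Its derivative $dF(v)$ is then invariant too. Hence the rational form
$$\frac{f^*\Omega_0}{n_f}=\frac{d(F\circ f)}{dF(v)}$$
is invariant under all $d$ involutions.

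Now let $f\to f_0$. The spaces $H^0(f^*N_0)$ have constant dimension. After normalizing and passing to a subsequence, $n_f$ tends to a nonzero section $n$ of $f_0^*N_0$. The nonzero rational form $f_0^*\Omega_0/n$ on $L$ is invariant under the involutions of $\cF_a$. By Lemma 1 (iii), $\cF_a$ is of Darboux type, a contradiction. $\Box$

\section{The reducible centers.}

Let $R$ be the zero divisor of $s$, regarded as a curve in $\PP^2$. After removing finitely many more points from $S$, we have an exact sequence of vector bundles on $S$,
\begin{equation}\label{nor}
0\to T\cF_a(R)\to E\to\cN\to0 ,
\end{equation}
where $\cN$ has rank $r-1$. At a general point, $\cN$ is the normal space of the surface $\varphi(S)$ in $M$, since this surface is transverse to $\cG_0$ there.

A vector $\eta\in T_aZ$ has local lifts $(\eta,-\zeta)$ tangent to $\cG$, where $\omega_a(\zeta)=g_\eta$. They are unique modulo $X$. Their images under $d\psi$ therefore define a section $n_\eta\in H^0(S,\cN)$, the normal velocity of the surface $\varphi(S)$. Put
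$$U=\{\eta\in T_aZ:\ n_\eta=0\}.$$

\head{Proposition 4.} {\it The following statements hold:}

\itm{i} $r+\deg R\leq d-1$.

\itm{ii} {\it The rank of {\rm ev} on $U$ is at least $c-(d-2)^2$.}

\itm{iii} {\it For $\eta\in U$ there is a rational vector field $\zeta$ on $\PP^2$, with polar divisor at most $R$, such that $\omega_a(\zeta)=g_\eta$ and $d\psi(\eta,-\zeta)=0$. If $g_\eta(p_i)\neq0$, then $p_i\in R$.}

\head{Proof.} (i) Since $\psi$ is dominant, the sections $n_\eta$ generate $\cN$ at a general point. So $\cN|_L=\bigoplus\cO(e_j)$ with all $e_j\geq0$. By (\ref{nor}) and Proposition 3,
\begin{equation}\label{deg}
0\leq\sum e_j=\deg E|_L+d-1-\deg R\leq d-1-r-\deg R .
\end{equation}

(ii) Let $\eta\in T_aZ_L(a)$, and let $z$ be a very general point of $L$. The algebraic variety $Z_L(a)\times\{z\}$ is tangent to $\cG$ and passes through a very general point of $Z\times\PP^2$. So $\psi$ contracts it, and $d\psi(\eta,0)=0$ at $(a,z)$. Thus $n_\eta$ vanishes on $L$.

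Filter the sections of $\cN$ by their order of vanishing along $L$. Those which vanish on $L$ form a space of dimension at most
$$\sum_{k\geq1}h^0(\cN|_L(-k))=\sum_j\tfrac12e_j(e_j+1).$$
If $r=1$, this is zero. If $r\geq2$, then $\sum e_j\leq d-3$ by (\ref{deg}). In both cases the dimension is at most $\frac12(d-2)(d-3)$. This bounds the codimension of $U\cap T_aZ_L(a)$ in $T_aZ_L(a)$. By Proposition 2 (i), the rank of ev on $U$ is at least
$$c-\tfrac12(d-1)(d-2)-\tfrac12(d-2)(d-3)=c-(d-2)^2 .$$

(iii) By (\ref{nor}), the image of a local lift of $\eta$ equals $k\,s(X)$, where $k$ is meromorphic with poles bounded by $R$. Subtracting $kX$, we get a lift annihilated by $d\psi$. Such a lift is unique, so it is defined on all of $S$ and extends to $\PP^2$. If $p_i\notin R$, then $\zeta$ is holomorphic at $p_i$, and $g_\eta=\omega_a(\zeta)$ vanishes there. $\Box$

\head{Proof of Theorem 3.} Let $\cF$ be not of Darboux type, and let $a_*\in\cC$ be the corresponding point. Since $c>(d-2)^2$, Proposition 4 (ii) and (iii) show that $R$ is not empty. Then (i) gives $d\geq3$.

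Sending $a$ to the closure of the surface $\psi(a,\PP^2)$ defines a rational map from $Z$ to the Hilbert scheme of $M$. Its fiber through the general point $a$ is smooth there, with tangent space $U$. Choose $\eta\in U$ with $g_\eta(p_i)\neq0$ for at least $c-(d-2)^2$ indices $i$. Choose a smooth algebraic curve $B$ in this fiber, passing through $a$ in the direction $\eta$. Then $\psi$ restricts to a dominant rational map
$$\psi:\ B\times\PP^2\dashrightarrow S_1,$$
where $S_1$ is a smooth projective model of the fixed image surface. The restriction of $\cG$ is the pull-back of a foliation $\cF_1$ on $S_1$. Since $\cF_a$ has no rational first integral, $\cF_1$ has only finitely many invariant algebraic curves, by the Darboux--Jouanolou theorem \cite{IY}.

For each of the chosen indices, let $\Sigma=\{(b,p_i(b)):b\in B\}$. At a general point of $\Sigma$ the potential does not vanish. So $\cG$ is regular there and transverse to $\Sigma$. As in Section 5, we choose $S_1$ so that the exceptional divisor of the blow-up of each $\Sigma$ is not mapped to a point.

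We claim that $\psi$ is holomorphic at a general point of $\Sigma$. Otherwise, a resolution of $\psi$ has a divisor $D$ over $\Sigma$ such that the fibers of $D\to\Sigma$ are not contracted by $\psi$. Work near a general point of $D$, whose image is a regular point of $\cF_1$. Let $F_1$ be a local first integral of $\cF_1$, and let $F$ be the lift of a submersive local first integral of $\cG$ near $\Sigma$. The function $F|_D$ is a submersion whose level sets are the fibers of $D\to\Sigma$. Also, $F_1\circ\psi$ is a nonconstant function of $F$. So the images of these fibers are algebraic curves which lie locally in infinitely many different level sets of $F_1$. This contradiction proves the claim.

It follows that $\psi(\Sigma)$ is the image of the exceptional divisor of the blow-up of $\Sigma$. It is therefore a curve, and its general point is regular for $\cF_1$. Thus for general $b\in B$, all the chosen centers of $\cF_b$ are rationally reducible.

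Such points $b$ accumulate at $a$. The very general points $a\in Z$ accumulate at $a_0$, and the possible choices of $a_0$ are dense in $\cC_1$. Hence $a_*$ is a limit of such points $b$. $\Box$

\section{The cubic systems.}

Foliations of degree at most one are of Darboux type. By Theorem 3, so are those of degree two with a Morse center. It remains to consider a point $a_*$ with $d=3$ and $c\geq2$ which is not of Darboux type. We keep the notation of Sections 4--6, except that $L$ is again the fixed line of Section 4, with equation $\ell_L=0$. Since $R$ is not empty, Proposition 4 (i) gives
\begin{equation}\label{cub}
r=1,\qquad \deg R=1,\qquad \cN=0,\qquad U=T_aZ .
\end{equation}

\head{Lemma 2.} {\it Let $p,q$ be nondegenerate singular points of a foliation of degree three. The quartic forms which belong to $\cI$ at all other singular points make up a space of dimension $4$. It contains a form $G$ with $G(p)G(q)\neq0$.}

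\head{Proof.} We impose 11 linear conditions on a space of dimension 15, so the dimension is at least 4. By (\ref{kos}), the forms which in addition vanish at $p$ and $q$ make up a space of dimension $h^0(T\PP^2(-1))=3$. The foliation is given by a section of $T\PP^2(2)$, and $K_{\PP^2}\otimes\det(T\PP^2(2))=\cO(4)$. By the residue theorem \cite{GH}, the local residues of any quartic with respect to this section add up to zero. The residue vanishes at the points where $G\in\cI$. We get a relation $\alpha G(p)+\beta G(q)=0$ with $\alpha\beta\neq0$, and the lemma follows. $\Box$

\vspace{2ex}
Take $a\in\cC^\circ$ and two of its marked centers $p,q$, and put
$$g=\ell_LG .$$
By Proposition 1, there is a vector $\xi$ such that $g-g_\xi$ belongs to $\cI$ everywhere. By (\ref{kos}), $g-g_\xi=\omega_a(\zeta)$ with $\zeta\in H^0(T\PP^2)$. So $g$ is the potential of an unfolding $\eta$ tangent to $\cC_1$. By (\ref{tan}), $\eta$ is tangent to $Z_L(a)$, and hence to $Z$ when $a$ is a general point of $Z$. Note that $g(p)g(q)\neq0$.

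\head{Proof of Theorem 2.} By (\ref{cub}) and Proposition 4 (iii), for very general $a\in Z$ any two marked centers lie on the line $R$. Collinearity is a closed condition, so it holds at $a_0$ and then throughout $\cC_1$. Thus all the centers of $a_*$ lie on a line.

A line through four singular points of a foliation of degree three is invariant and contains no other singular point. If all four were Morse centers, the sum of the Camacho--Sad indices along the line would be $-4$. But this sum equals 1, see \cite{IY}. $\Box$

\head{Proof of Theorem 1.} We mark the two points $p,q$ and take $L$ real. We have to show that the reversibility found at general points of $\cC_1$ survives at $a_*$. For this we construct the involution in a way which is regular at $a_*$.

By Lemma 2, we can choose $G$ depending regularly on $a$ near $a_*$. Let $\ell=0$ be the equation of the line through $p(a)$ and $q(a)$. Then $\ell g$ belongs to $\cI$ everywhere. By (\ref{kos}) twisted by $\cO(1)$, there is a unique $Y\in H^0(T\PP^2(1))$ with
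\begin{equation}\label{Y}
\omega_a(Y)=\ell g .
\end{equation}
We remove the freedom of adding a multiple of $\omega_a$ to $\eta$ by one linear condition. Then $\eta$ and $Y$ solve linear systems with injective matrices. These systems are solvable on a dense subset of $\cC_1$, and so on all of $\cC_1$ near $a_*$. By Cramer's rule, $\eta$ and $Y$ are given near $a_*$ by regular expressions, which we may take with real coefficients. The vector field $\eta$ is tangent to $\cC_1$ and to each variety $Z$.

Let $a(t)$ be the trajectory of $\eta$ with $a(0)=a$. For $z\in\CC^2$ near $p$, consider the system
\begin{equation}\label{flow}
\frac{dt}{d\tau}=\ell_{a(t)}(z),\qquad \frac{dz}{d\tau}=-Y_{a(t)}(z).
\end{equation}
By (\ref{Y}), its trajectories are tangent to the foliation $\omega_{a(t)}+g\,dt=0$, which is regular at $(0,p)$. At a very general point of $Z$, the field $\zeta$ of Proposition 4 (iii) equals $Y/\ell$, by (\ref{cub}) and the uniqueness in (\ref{Y}). Hence, for general $a\in Z$, the map $\psi$ is constant along the trajectories of (\ref{flow}).

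Differentiate (\ref{Y}) at $p$, for $a=a_*$. Since $g(p)\neq0$, the vector $Y(p)$ is nonzero and is orthogonal to the line $pq$ with respect to the Hessian of the local first integral. This Hessian is definite, because $p$ is a real center. So $d\ell(Y(p))\neq0$.

The solution of (\ref{flow}) starting at $(0,z)$ has $t(\tau)=\tau\,w(\tau,z,a)$, where
$$w(0,z,a)=\ell_a(z),\qquad \partial_\tau w(0,p,a_*)=-\tfrac12\,d\ell(Y(p))\neq0 .$$
By the implicit function theorem, it meets $t=0$ at a second point $(0,\sigma_a(z))$, which is holomorphic in $(z,a)$ near $(p,a_*)$. The map $\sigma_a$ is an involution with fixed set $\ell_a=0$, and it preserves the local first integral of $\cF_a$. For $a=a_*$ it is real, so it maps each small closed orbit to itself. For general $a\in Z$ near $a_*$ we have
\begin{equation}\label{inv}
\psi(a,\sigma_a(z))=\psi(a,z).
\end{equation}

Let $\Delta_k$ be the set of $a\in\cC_1$ near $a_*$ for which there is a space $\Lambda$ of polynomials of degree at most $k$ with
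$$\dim\Lambda=k+2,\qquad A\cdot(B\circ\sigma_a)=B\cdot(A\circ\sigma_a)\quad\mbox{for all } A,B\in\Lambda .$$
As the Grassmannian is compact, $\Delta_k$ is a closed analytic set.

By (\ref{inv}), for general $a\in Z$ near $a_*$ there are three polynomials whose two ratios are algebraically independent and invariant under $\sigma_a$. Their degrees are bounded by a number $m$ depending only on $Z$. The monomials of degree $2m$ in these polynomials span a space of dimension $(2m+1)(m+1)\geq2m^2+2$. So these points $a$ lie in $\Delta_{2m^2}$, and so does their limit $a_0$. Thus the sets $\Delta_k$ contain all very general points of $\cC_1$ near $a_*$. By Baire's theorem, one of them contains an irreducible component of the germ of $\cC_1$ at $a_*$. Therefore $a_*\in\Delta_k$ for some $k$.

The ratios of elements of the corresponding space $\Lambda$ generate a field of transcendence degree two. Otherwise $\Lambda$ would map the plane onto a curve, and a general line would dominate this curve. Restriction to the line would then be injective on $\Lambda$, giving $\dim\Lambda\leq k+1$.

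Hence the field $\mathcal{K}$ of rational functions invariant under $\sigma=\sigma_{a_*}$ has finite index in $\CC(x,y)$. In particular, $\sigma$ is algebraic. For $A,B\in\mathcal{K}$ with $X(B)\neq0$, the slope $X(A)/X(B)$ also belongs to $\mathcal{K}$, because $\sigma$ preserves $\cF$. So $\cF$ is pulled back from a surface with function field $\mathcal{K}$. $\Box$

\head{Proof of Corollary 1.} The return map along the loop is the identity. It is the composition of the Dulac map of $q$ with an analytic diffeomorphism, so the Dulac map is itself an analytic diffeomorphism. Therefore the trace at $q$ vanishes. A first nonzero saddle quantity would produce a term $s^{k+1}\log s$ in the Dulac map \cite{Ro}, so all saddle quantities vanish. Thus $q$ is a Morse center, and Theorem 1 applies. $\Box$

\vspace{2ex}
For a system close to the 8-loop Hamiltonian system, the return map is analytic on a transversal segment joining the center to the stable separatrix. If the center persists, this map is the identity on the whole segment. So the loop persists too, and Corollary 1 applies as stated in the Introduction.

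\head{Example.} The system
$$\dot x=2y,\qquad \dot y=xy^2-b(x),\qquad b(x)=x(x-1)(x-2),$$
is reversible in $y$. It has centers at $(0,0)$ and $(2,0)$ and an integrable saddle at $(1,0)$. It has the integrating factor $e^{-x^2/2}$ and the first integral
$$y^2e^{-x^2/2}+\int b(x)e^{-x^2/2}dx .$$
If it had a rational integrating factor $A$, then $Ae^{x^2/2}$ would be another first integral, and the primitive above would be elementary. By Liouville's theorem we would have $b=k'-xk$ for some polynomial $k$. This is impossible, since $\int_{-\infty}^{\infty}b\,e^{-x^2/2}dx=-3\sqrt{2\pi}\neq0$. Hence the second alternative in Theorem 1 is needed, and Theorem 2 fails for three Morse centers on a line.

\end{document}
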